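\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,mathpazo}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Repair}{\textsc{Repair}}

\title{First-Order Model Checking on Dynamic Planar Graphs\\ and Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-order properties of planar graphs, and of permutations that avoid a fixed pattern, can be decided in linear time. Dvo\v{r}\'ak and T\r{u}ma (WADS'13) maintained existential properties of sparse graphs under edge insertions and deletions, and asked whether this can be done for all of first-order logic.

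We answer their question for planar graphs. Every fixed first-order property can be maintained deterministically in $O(\log^3 n)$ amortized time per edge update, and in $\log^{1+o(1)}n$ time if the updates specify the embedding. The same data structure detects any fixed pattern in an arbitrary permutation under insertions and deletions, in $\log^{1+o(1)}n$ amortized time. This is a dynamic version of the theorem of Guillemot and Marx (SODA'14).

Both results follow from a theorem on strings with a sparse matching, whose update time is optimal up to a factor $(\log\log n)^{O(1)}$. The main tool is recursive block contraction, which D\"urr, Merino, W\k{e}grzycki, and Yingchareonthawornchai recently used for binary search trees. We show how to maintain all levels of the contraction while the input changes.
\end{abstract}

\section{Introduction}

A model-checking algorithm decides whether a finite structure satisfies a logical sentence. First-order (FO) sentences express properties such as containing a fixed subgraph or having a dominating set of a fixed size. They can be evaluated in linear time on planar graphs~\cite{FG01}, and more generally on classes of bounded expansion~\cite{DKT13}. Permutations have a parallel theory. Guillemot and Marx~\cite{GM14} detect any fixed pattern in linear time, and their method extends to all FO properties of permutations that avoid a fixed pattern~\cite{BKTW22}.

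When the input changes by one edge or one point, linear time is too slow. Dvo\v{r}\'ak and T\r{u}ma~\cite{DT13} maintain the number of induced copies of a fixed graph, in any class of bounded expansion, in polylogarithmic amortized time. This handles existential sentences. They raised the question of a fully dynamic structure for all of FO. To our knowledge, it has remained open even in the following case.
\begin{quote}
Can every fixed first-order property of a planar graph be maintained under edge insertions and deletions in polylogarithmic time per update?
\end{quote}
For permutations, we know of no such result even for detecting a general fixed pattern. Table~\ref{tab:bounds} lists the earlier bounds.

\paragraph{Broader Context: Dynamic meta-theorems.}
Quantifier alternation has been handled dynamically under two main restrictions. On graphs of bounded degree, an update affects a bounded number of neighborhoods, and FO properties can be maintained in constant time~\cite{BKS18}. On graphs of bounded treewidth, one can maintain a tree decomposition and run an automaton on it~\cite{KMN23,Kor25}. Planar graphs satisfy neither restriction.

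\paragraph{Barrier for Improvements.}
In a planar graph, one new edge can change the radius-two neighborhoods of linearly many vertices. It can therefore change the value of a subformula at all of them, which prevents a direct use of locality or of quantifier elimination. Algorithms based on twin-width avoid evaluating subformulas at individual vertices. However, they run along a contraction sequence that is built from the whole input, and we know of no earlier way to repair such a sequence quickly.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Input}&\textbf{Property}&\textbf{Update time}&\textbf{Source}\\
\midrule
Bounded degree&FO&$O(1)$&\cite{BKS18}\\
Bounded treewidth&Monadic second-order&$O(\log n)$&\cite{Kor25}\\
Bounded expansion&Existential FO&$\log^{O(1)}n$&\cite{DT13}\\
Planar&FO&$O(n)$, by recomputing&\cite{FG01}\\
Any permutation&Fixed pattern&$O(n)$, by recomputing&\cite{GM14}\\
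\midrule
Planar&FO&$O(\log^3 n)$&\textbf{This work}\\
Planar, embedding given&FO&$\log^{1+o(1)}n$&\textbf{This work}\\
Pattern-avoiding permutation&FO&$\log^{1+o(1)}n$&\textbf{This work}\\
Any permutation&Fixed pattern&$\log^{1+o(1)}n$&\textbf{This work}\\
\bottomrule
\end{tabular}
\caption{Amortized update times for a fixed property.}
\label{tab:bounds}
\end{table}

\paragraph{Our Results.}
We treat both settings in one model. A \emph{matched string} is a linearly ordered set of \emph{positions}, labelled from a finite alphabet, together with a partial matching whose edges are called \emph{arcs}. It is \emph{$c$-sparse} if, for every partition into $t$ intervals, at most $ct$ pairs of distinct intervals are joined by an arc. Formulas may refer to the order, the labels and the arcs. An \emph{update} does one of the following:
\begin{itemize}
\item inserts or deletes an unmatched position, or changes a label;
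\item adds or removes an arc;
\item moves an interval to another place in the string, or reverses an interval.
\end{itemize}

\begin{theorem}\label{thm:main}
Fix $c$, an alphabet, and finitely many FO formulas $\varphi(x)$. There are a constant $\gamma$ and a deterministic data structure for a matched string that is $c$-sparse and has at most $n$ positions at all times, with the following guarantee. After each update it returns, for each formula, a position satisfying it, or reports that there is none. Initialization and any $M$ updates take total time
\[
O\bigl((n+M\log n)(\log\log n)^{\gamma}\bigr).
\]
\end{theorem}

Only the power of $\log\log n$ and the leading constant depend on the formulas. The factor $\log n$ is necessary in the cell-probe model (Proposition~\ref{prop:lower}).

\paragraph{Consequence for planar graphs.}
Walking around a spanning forest turns an embedded planar graph into a $4$-sparse string. This answers the question above.

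\begin{theorem}\label{thm:planar}
Fix an FO sentence $\varphi$. Let $G$ be a simple graph on $n$ vertices, initially edgeless, that remains planar under edge insertions and deletions. After $n\log^{O(1)}n$ preprocessing, one can deterministically maintain whether $G\models\varphi$ in $O(\log^3n)$ amortized time per update. If each insertion specifies where the edge goes in the current planar embedding, the amortized time is $\log n\,(\log\log n)^{O(1)}$.
\end{theorem}

The question of Dvo\v{r}\'ak and T\r{u}ma for arbitrary classes of bounded expansion is not settled here.

\paragraph{Consequence for permutations.}
View a permutation as a set of points with distinct $x$-coordinates and distinct $y$-coordinates. Formulas may use both coordinate orders.

\begin{theorem}\label{thm:perm}
Fix a pattern $\pi$. Consider an initially empty set of at most $n$ points under insertions and deletions. After $n(\log\log n)^{O(1)}$ preprocessing, each of the following can be maintained deterministically in $\log n\,(\log\log n)^{O(1)}$ amortized time per update:
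\begin{enumerate}
\item the truth of a fixed FO sentence, provided that the set always avoids $\pi$;
\item whether the set contains $\pi$, and an occurrence if it does, with no promise on the set.
\end{enumerate}
\end{theorem}

\subsection{Convention}
We use a word RAM with $\Theta(\log n)$-bit words. Updates refer to positions by pointers, and coordinates are only compared. The integer $c\ge1$, the alphabet, the formulas and the pattern are fixed. Constants in $O(\cdot)$ and exponents in $\poly(\cdot)$ may depend on them. Logarithms are binary and $n\ge4$.

\subsection{Further Related Work}
\paragraph{Block contraction.}
Our starting point is the algorithm of D\"urr, Merino, W\k{e}grzycki, and Yingchareonthawornchai~\cite{DMWY26} for pattern-avoiding access to binary search trees. They contract both axes of the input and keep a representative for each occupied block. By the Marcus--Tardos theorem~\cite{MT04}, the instance shrinks by a factor that exceeds the overhead of recursing on it. Their online algorithm closes a time interval once it has visited enough key ranges, following Opler~\cite{Opl24}. Bounded-degree contractions of a static permutation go back to Guillemot and Marx~\cite{GM14}.

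\paragraph{Twin-width.}
We evaluate formulas with the local types of Gajarsk\'y, Pilipczuk, Przybyszewski, and Toru\'nczyk~\cite{GPPT22}, which reformulate the algorithm of~\cite{BKTW22}. Their composition rules are not new, but we prove the version we need. Bosek et al.~\cite{BCK26} give a dynamic representation of twin-ordered matrices that answers queries to individual entries.

\paragraph{Dynamic planar graphs.}
Representing an embedded graph through a spanning tree is standard~\cite{EIT92}. When no embedding is supplied, we use the one maintained by Holm and Rotenberg~\cite{HR20}. That algorithm accounts for the bound $O(\log^3n)$.

\subsection{Technical overview}
We maintain nested interval partitions $P_0,\dots,P_L$ of the string, where $L=\lceil\log n\rceil$. Contracting the parts of a level gives a graph, and we keep its degree below a bound $D$. Each part has a table of logical information, computed from nearby tables one level down. We add two ideas to this static picture.

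\paragraph{Idea 1: Contraction in space and time.}
An update first cuts every level at the places it affects. The update itself then concerns only single positions or the order of the top-level parts. Cuts accumulate, so we discard level $j$ every $2^{L-j}$ updates and contract level $j-1$ afresh. Such a schedule is familiar from Bentley and Saxe~\cite{BS80}.

Between these resets, a cut can raise the degrees of neighboring parts and force more cuts. We do not bound an individual cascade. We charge forced cuts to the creation of occupied blocks, and sparsity bounds the number of blocks by a constant times the number of parts. As in~\cite{DMWY26}, a large enough contraction factor makes the resulting recurrence close.

\paragraph{Idea 2: Staggered thresholds.}
The charging argument needs slack: a part that is split must leave pieces well below the threshold. If all levels have the same threshold, a single child may already be almost at it. Increasing the threshold at every level supplies slack, but gives $D=\Theta(\log n)$. Cutting through all lower levels also supplies slack, but then each level receives cuts from up to $L$ others.

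We let the threshold of level $j$ grow with the number of ones in the binary expansion of $j$. A forced cut descends to the level obtained by clearing the lowest one, as in a Fenwick tree~\cite{Fen94}. Each level then receives cuts from $O(\log L)$ others, and $D=O(\log^2L)$ suffices. A VC-dimension bound shows that the tables have size polynomial in $D$.

\section{Preliminaries}

\subsection{Forbidden submatrices and sparse strings}

\begin{theorem}[Marcus and Tardos~\cite{MT04}]\label{thm:mt}
For every permutation $\pi$ there is a constant $c_\pi$ such that an $a\times b$ binary matrix avoiding the permutation matrix of $\pi$ has at most $c_\pi\max\{a,b\}$ ones.
\end{theorem}

For an interval partition $P$ of a matched string, let $G_P$ be the simple graph on $P$ in which two parts are adjacent if an arc joins them. Thus $c$-sparsity says that $G_P$ has at most $c|P|$ edges for every $P$. The distance $\dist_P$ between two positions is the distance between their parts in $G_P$. For tuples, we take the minimum over their entries.

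\begin{observation}\label{obs:update}
One update turns a $c$-sparse string into a $4c$-sparse string.
\end{observation}
\begin{proof}
Take a partition of the new string into $t$ intervals. After a move or a reversal, at most three more cuts refine it to an interval partition of the old string. So there are at most $c(t+3)\le4ct$ edges. A new arc adds at most one edge, and the remaining updates preserve $c$-sparsity.
\end{proof}

\subsection{First-order logic}
We need one result from structural graph theory. It combines the grid theorem and the transduction theorem for twin-width~\cite{BKTW22} with a theorem of Baldwin and Shelah~\cite{BS85}. It is usually stated as ``classes of bounded twin-width are monadically dependent''; see also~\cite{BGO24}.

\begin{theorem}[\cite{BKTW22,BS85}]\label{thm:nip}
Fix $t$, a finite signature of unary and binary relations, and an FO formula $\psi(\bar x;\bar y)$. There is $h$ with the following property. Suppose that a finite structure has an ordering of its elements in which every division of the matrix of its binary relations into $t\times t$ contiguous zones has a constant zone. Then the family of sets $\{\bar b:\psi(\bar a;\bar b)\}$, over all tuples $\bar a$, has VC-dimension at most $h$.
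\end{theorem}

\begin{corollary}\label{cor:traces}
Consider a $c$-sparse string with one additional unary relation, a fixed formula $\psi(\bar x;\bar y)$, and a set $R$ of tuples. There are at most $(|R|+1)^{O(1)}$ distinct sets $\{\bar b\in R:\psi(\bar a;\bar b)\}$.
\end{corollary}
\begin{proof}
Use the order of the string and $t=4c+2$. In a $t\times t$ division, at most $2t-1$ zones have intersecting row and column intervals. Any other zone is constant unless it contains an arc. The common refinement of the row and column divisions has at most $2t-1$ parts, so at most $2c(2t-1)$ of these other zones contain an arc. As $(2c+1)(2t-1)<t^2$, some zone is constant. Apply Theorem~\ref{thm:nip} and the Sauer--Shelah lemma~\cite{Sau72}.
\end{proof}

\subsection{Hierarchies}
A \emph{hierarchy} is a sequence of interval partitions $P_0,\dots,P_{L+1}$, each refining the next. The parts of $P_0$ are the single positions, and $P_{L+1}$ has one part, the \emph{root}. The \emph{children} of $X\in P_j$ are the parts of $P_{j-1}$ inside $X$. The same set may be a part at several levels. We omit the trivial case of an empty string.

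Every part has an \emph{orientation}, which is the string order on its positions or the reverse of that order. The root is oriented like the string. A part stores its parent, its children in its own orientation, and one bit per child saying whether their orientations agree. We also store each graph $G_{P_i}$ by adjacency lists.

A \emph{block} of level $i$ is an ordered pair $(Z,Y)$ of equal or adjacent parts of $P_i$. It \emph{belongs} to $Z$. The \emph{size} $s(Z)$ is the number of blocks belonging to $Z$, that is, one plus its degree. The \emph{weight} $w(X)$ of a part $X\in P_j$, $j\geq 1$, is the total size of its children. Write $W_j=\sum_{X\in P_j}w(X)$. The following facts are immediate.

\begin{observation}\label{obs:weights}\leavevmode
\begin{enumerate}
\item Both $s(X)$ and the number of children of $X$ are at most $w(X)$.
\item If a set is a part at levels $i\le i'$, its size at level $i'$ is at most its size at level $i$.
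\item If the string is $c$-sparse, then $W_j\le(2c+1)|P_{j-1}|$.
\end{enumerate}
\end{observation}

A part $X$ can be \emph{split} at any set of boundaries between its children in $O(w(X))$ time. We distribute the children, scan their edges to find the edges of the pieces, and update the stored sizes and weights. The pieces inherit the orientation of $X$.

To \emph{isolate} some parts of $P_i$ up to level $j$, we process the levels $i+1,\dots,j$ in order. At each level we split immediately before and after each of the chosen sets, unless a boundary is already there.

\section{Static Warmup}
We first recover the static result, which is known from~\cite{BKTW22}. This introduces the tables that the dynamic algorithm maintains.

\begin{proposition}[Static version of Theorem~\ref{thm:main}]\label{prop:static}
In a $c$-sparse string with $n$ positions, a position satisfying a fixed formula $\varphi(x)$ can be found in $O(n)$ time, if one exists.
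\end{proposition}

Let $q\ge1$ bound the quantifier rank of our formulas. Let $P$ be a level of a hierarchy and $\bar a$ a nonempty tuple of positions. The \emph{type} $\tau_P^0(\bar a)$ records the part and the label of each entry, and which entries are equal or matched. For two entries in the same part, it also records their order in the orientation of that part. For $k\ge1$, set
\[
\tau_P^k(\bar a)=\Bigl(\tau_P^0(\bar a),\ \bigl\{\tau_P^{k-1}(\bar ab):\dist_P(\bar a,b)\le2^{k-1}\bigr\}\Bigr).
\]
The \emph{table} of $X\in P$ is the set $\{\tau_P^q(a):a\in X\}$, with one witness $a$ for each member. The definition has two consequences.

\begin{observation}\label{obs:local}\leavevmode
\begin{enumerate}
\item For $a\in X$, the type $\tau_P^q(a)$ depends only on the parts within distance $2^q-1$ of $X$: their names, positions, labels and orientations, and the arcs among them. It does not depend on the order between different parts.
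\item At the root, all distances are zero and $\tau^q(a)$ is the ordinary rank-$q$ type of $a$. So the table of the root yields a position satisfying $\varphi$, if there is one.
\end{enumerate}
\end{observation}

A table at level $0$ concerns one position and its partner, and takes constant time to compute. The next lemma handles the other levels.

\begin{lemma}\label{lem:tables}
Let $P,Q$ be consecutive levels of a hierarchy on a $c$-sparse string, with $P$ finer. Suppose that $G_P$ and $G_Q$ have degree at most $D\ge2$, and that each part of $Q$ has at most $D$ children. Given the tables of $P$, the table of any part of $Q$ can be computed in $\poly(D)$ time.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:static} assuming Lemma~\ref{lem:tables}]
Set $d=8(2c+1)$. Build $P_j$ by greedily packing consecutive parts of $P_{j-1}$ into groups of weight at most $d$. This is possible because, by induction and Observation~\ref{obs:weights}(1), every part has size at most $d$. Two consecutive groups have total weight above $d$, so
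\[
|P_j|\le 2W_j/d+1\le|P_{j-1}|/4+1.
\]
We therefore reach a single part after creating $O(n)$ parts. Compute their tables from the bottom up with $D=d$, and inspect the root.
\end{proof}

In the dynamic setting $D$ will not be constant. The number of conceivable types grows as a tower of exponentials in $D$, so we first show that few of them occur.

\begin{claim}\label{clm:few}
Fix $k$ and $r$, and let $G_P$ have degree at most $D$. For any parts $X_1,\dots,X_r$, the tuples in $X_1\times\dots\times X_r$ have $\poly(D)$ distinct types $\tau_P^k$. Each of them can be written down in $\poly(D)$ words.
\end{claim}
\begin{proof}
Mark the first position of every part by a unary relation. Lying in the same part, and having distance at most a fixed number, are then FO-definable. By induction on $k$, so is the relation $E_k(\bar x,\bar y)$ saying that $\tau_P^k(\bar x)=\tau_P^k(\bar y)$. Indeed, equality of the two sets in the definition is a back-and-forth condition on $E_{k-1}$. Orientations play no role here, since tuples of equal type lie in the same parts.

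We prove the bound by induction on $k$, for all $r$. For $k=0$ there are $O(1)$ types. Let $k\ge1$, and consider the tuples $\bar ab$ with $\bar a\in X_1\times\dots\times X_r$ and $\dist_P(\bar a,b)\le2^{k-1}$. Let $R$ contain one such tuple for each type $\tau_P^{k-1}$ that they realize. There are $\poly(D)$ choices for the part of $b$, so $|R|\le\poly(D)$ by induction. The type $\tau_P^k(\bar a)$ is determined by $\tau_P^0(\bar a)$ and by the set of $\bar y\in R$ satisfying
\[
\exists z\ \bigl(\dist_P(\bar a,z)\le2^{k-1}\ \wedge\ E_{k-1}(\bar az,\bar y)\bigr).
\]
Corollary~\ref{cor:traces} bounds the number of these sets by $\poly(D)$. Finally, a type has at most $|R|$ members, each of size $\poly(D)$ by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tables}]
We define three operations by recursion on $k\le q$. They find distances by searches of bounded depth in $G_P$ and $G_Q$.

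\emph{Truncation} computes $\tau_P^{k-1}(\bar a)$ from $\tau_P^k(\bar a)$. For $k=1$, take the first component. For $k\ge2$, keep the members whose last entry is within distance $2^{k-2}$ of $\bar a$, and truncate them.

\emph{Product} applies when $\dist_P(\bar a,\bar b)>2^k$. From $\tau_P^k(\bar a)$ and $\tau_P^k(\bar b)$, it computes the type $\tau_P^k$ of any prescribed interleaving of the two tuples. For $k=0$, the tuples occupy different and nonadjacent parts, so there is no equality, arc or order to record between them. For $k\ge1$, let $z$ be within distance $2^{k-1}$ of $\bar a$. Then $\dist_P(\bar az,\bar b)>2^{k-1}$. The member for $z$ is therefore the product of a member of $\tau_P^k(\bar a)$ with the truncation of $\tau_P^k(\bar b)$. Positions near $\bar b$ are symmetric.

\emph{Lifting} computes $\tau_Q^k(\bar a)$ from $\tau_P^k(\bar a)$ and the tables of $P$. For $k=0$, replace each part by its parent. The order inside the parent follows from its list of children and their orientation bits. For $k\ge1$, we list the types $\tau_P^{k-1}(\bar ab)$ over all $b$ with $\dist_Q(\bar a,b)\le2^{k-1}$, and lift each recursively. Since $\dist_Q\le\dist_P$, these positions $b$ fall into two groups.
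\begin{itemize}
\item If $\dist_P(\bar a,b)\le2^{k-1}$, the required types are exactly the members of $\tau_P^k(\bar a)$.
\item The other positions fill $\poly(D)$ parts of $P$, which we can enumerate. For each such part, truncate the members of its table to rank $k-1$, and take their products with $\tau_P^{k-1}(\bar a)$.
\end{itemize}

The table of $X\in Q$ consists of the lifts of all members of the tables of its children, with the same witnesses. We remove duplicates from every set by sorting. Every intermediate result is then the type of an actual tuple of bounded length, and has size $\poly(D)$ by Claim~\ref{clm:few}. The recursion has bounded depth and each loop has $\poly(D)$ iterations.
\end{proof}

\section{Dynamic Algorithm}
We now maintain a hierarchy under updates. A part is \emph{touched} by an update if it is created during that update, or if it contains a position whose label or arc changes. At initialization all parts are touched. An untouched part will keep its name, positions and orientation.

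\begin{lemma}\label{lem:hierarchy}
Let $L=\lceil\log n\rceil$. For some $D=O((\log\log n)^2)$, a hierarchy on a dynamic $c$-sparse string with at most $n$ positions can be maintained so that the following hold.
\begin{enumerate}
\item After each update, all weights at levels $1,\dots,L$ are at most $D$, and $|P_i|\le11\cdot2^{L-i}$ for $0\le i\le L$.
\item Initialization and $M$ updates touch $O(n+ML)$ parts and take $(n+ML)\poly(D)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:hierarchy}]
After an update, process the levels from the bottom up. At each level, recompute the tables of the parts within distance $2^q$ of a touched part. Finally recompute the table of the root, which has at most $11$ children, and read off the answers.

We check that the other tables remain correct. An untouched part keeps all its incident arcs. If its current neighbors are also untouched, it therefore had exactly the same neighbors before the update. Hence, if no touched part is within distance $2^q$ of $X$, the ball of radius $2^q-1$ around $X$ is unchanged. By Observation~\ref{obs:local}, every position of $X$ keeps its type, so the table and its witnesses are still valid.

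Each touched part causes $\poly(D)$ recomputations. Each takes $\poly(D)$ time by Lemma~\ref{lem:tables} and Observation~\ref{obs:weights}(1). The total is $(n+ML)\poly(D)$, as claimed.
\end{proof}

It remains to prove Lemma~\ref{lem:hierarchy}. Section~\ref{sec:repair} explains how to split a part that is too heavy, and Section~\ref{sec:update} gives the update procedure. Section~\ref{sec:count} bounds the number of forced cuts.

\subsection{Block Contraction}\label{sec:repair}
For $1\le j\le L$, let $\nu(j)$ be the number of ones in the binary expansion of $j$. Let $j^-$ be obtained by clearing the lowest of these ones. We say that $j$ \emph{covers} the levels $i$ with $j^-<i\le j$. Set
\[
\lambda=\lfloor\log L\rfloor+1,\qquad g=16\lambda(2c+1),\qquad \theta_j=g\,\nu(j),\qquad D=g(\lambda+1).
\]
Distinct numbers with the same lowest one cover disjoint ranges. So each level is covered by at most $\lambda$ numbers $j\le L$.

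A part $X\in P_j$ is \emph{overweight} if $w(X)>\theta_j+g$. A level is \emph{balanced} if it has no overweight part, and then its weights are at most $D$. Level $0$ is always regarded as balanced. The thresholds are chosen so that
\begin{equation}\label{eq:slack}
s(Z)\le\theta_j\quad\text{for all }Z\in P_{j^-},\text{ whenever level }j^-\text{ is balanced.}
\end{equation}
For $j^-\ge1$, this follows from $s(Z)\le w(Z)\le\theta_{j^-}+g=\theta_j$. For $j^-=0$, it follows from $s(Z)\le2$.

\paragraph{The procedure \Repair.}
Let $X\in P_j$ be overweight, let $w=w(X)$, and suppose that all levels below $j$ are balanced.
\begin{enumerate}
\item For each block $(Z,Y)$ belonging to a child $Z$ of $X$, choose a \emph{representative} position in $Z$. If $Y\ne Z$, choose one that is matched into $Y$.
\item List these $w$ representatives along $X$, with multiplicity. \emph{Select} those of ranks $\theta_j,2\theta_j,\dots,p\theta_j$, where $p=\lfloor w/\theta_j\rfloor$.
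\item Isolate up to level $j$ the parts of $P_{j^-}$ that contain a selected representative.
\end{enumerate}

\begin{lemma}\label{lem:repair}
A call to \Repair{} has the following properties.
\begin{enumerate}
\item $1\le p\le2(w-\theta_j)/g$.
\item Every resulting piece of $X$ at level $j$ either has weight at most $\theta_j$ or contains fewer than $\theta_j$ representatives.
\item The call makes at most $2p$ cuts at each level covered by $j$, at least one at level $j$, and none at other levels.
\item It takes $p\,(j-j^-)\poly(D)$ time.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $w-\theta_j>g$ and $\theta_j\ge g$. Thus $1\le p\le1+(w-\theta_j)/\theta_j\le2(w-\theta_j)/g$.

A piece that is not one of the isolated parts contains no selected representative, so it contains fewer than $\theta_j$ representatives. An isolated part $Z\in P_{j^-}$ is now a part at levels $j-1$ and $j$. Its weight at level $j$ equals its size at level $j-1$. Since $P_{j^-}$ has not changed, this is at most $\theta_j$ by Observation~\ref{obs:weights}(2) and~\eqref{eq:slack}. This proves (2).

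In (3), only the lower bound needs an argument. If $X$ were not cut, it would itself be a part of $P_{j^-}$. The same reasoning would then give $w\le\theta_j$, a contradiction.

For (4), we need only the part of $P_{j^-}$ containing each representative. Given a block $(Z,Y)$ at a balanced level, a scan of the children of $Z$ and their edges finds a block one level down that lies within it. This takes $O(D)$ time. We trace all blocks down to level $j^-$ in this way, keeping those from the same child of $X$ in order as we descend. There are $w\le2pD$ blocks, and at most $D$ from each child, so the tracing meets the time bound.

Each part at a level below $j$ contains at most $D$ representatives, and so is cut into at most $2D+1$ pieces. Hence the weight of any part grows by a factor of at most $(2D+1)^2$ before that part is split. Each of the at most $p$ splits at a lower level therefore takes $\poly(D)$ time, and splitting $X$ takes $w\poly(D)$ time.
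\end{proof}

\subsection{Serving an update}\label{sec:update}
Let $T_i=2^{L-i}$. To \emph{reset} levels $\ell,\dots,L$ is to replace each of them by a new part consisting of the whole string. We initialize by building $P_0$, resetting levels $1,\dots,L$, and running Step~4 below. The $t$-th update has four steps.

\begin{enumerate}
\item \textbf{Cut.} If the update relabels or deletes a position, or changes an arc, isolate the one or two positions concerned up to level $L$. If it inserts a position, cut levels $1,\dots,L$ at the place of insertion. If it moves or reverses an interval, cut these levels at both ends of the interval and at the destination, if any.
\item \textbf{Modify.} Apply the update. A change of a position or an arc concerns only singleton parts, at every level up to $L$. A move rearranges the children of the root. A reversal reverses a run of these children and flips their orientation bits.
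\item \textbf{Reset.} Reset every level $j\in\{1,\dots,L\}$ for which $T_j$ divides $t$. These levels form a range $\ell,\dots,L$.
\item \textbf{Repair.} While some level among $1,\dots,L$ is unbalanced, call \Repair{} on an overweight part of the lowest such level.
\end{enumerate}

Steps 1 and 2 add at most four parts to each level. Step 4 terminates, since each call refines the hierarchy by Lemma~\ref{lem:repair}(3). At its end all levels are balanced.

\subsection{Counting the forced cuts}\label{sec:count}
An \emph{epoch} of level $j$ runs from a reset of that level until just before its next reset, or until the end of the execution. It contains at most $T_j$ executions of Steps 1 and 2. For $i\le j$, an epoch of level $i$ consists of at most $T_i/T_j$ epochs of level $j$. In particular, level $j-1$ is not reset inside an epoch of level $j$.

\begin{lemma}\label{lem:potential}
In one epoch of level $j$, the calls to \Repair{} at level $j$ select at most $2(W+2T_j)/g$ representatives, where $W$ is the value of $W_j$ at the end of the epoch.
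\end{lemma}
\begin{proof}
Write $z^+=\max\{z,0\}$, and define
\[
\Phi=\sum_{X\in P_j}(w(X)-\theta_j)^+.
\]
We track $\Phi-W_j$. It is at most $0$ at the start of the epoch and at least $-W$ at the end.

First consider Step 1, or a call to \Repair{} at any level. Such an operation only refines $P_{j-1}$ and $P_j$. Give each old block $(Z,Y)$ of level $j-1$ a representative $a\in Z$, matched into $Y$ if $Y\ne Z$. If the operation is a call at level $j$, use the representatives it chose, wherever it chose one. The \emph{successor} of the block is $(Z',Y')$, where $Z'$ is the resulting part containing $a$. Here $Y'=Z'$ if $Y=Z$, and otherwise $Y'$ contains the partner of $a$.

Distinct blocks have distinct successors. Call the blocks that are not successors \emph{new}. Their number is exactly the increase in $W_j$.

Suppose that an old part $X\in P_j$ becomes pieces $X_1,\dots,X_r$, possibly with $r=1$. Let the children of $X_h$ own $o_h$ successors and $n_h$ new blocks. Then $\sum_h o_h=w(X)$, and
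\[
\sum_h(o_h+n_h-\theta_j)^+\le\sum_h(o_h-\theta_j)^++\sum_hn_h\le(w(X)-\theta_j)^++\sum_hn_h.
\]
Summing over $X$ shows that $\Phi-W_j$ does not increase.

If the operation is \Repair$(X)$ at level $j$, we can say more about this $X$. By Lemma~\ref{lem:repair}(2), each piece has $o_h+n_h\le\theta_j$ or $o_h<\theta_j$. In both cases it contributes at most $n_h$ to $\Phi$. So $\Phi-W_j$ falls by at least $w(X)-\theta_j$, which is at least $gp/2$ by Lemma~\ref{lem:repair}(1).

Finally consider Step 2. Adding a position or an arc raises $\Phi$ by no more than it raises $W_j$. Removing one does not raise $\Phi$, and lowers $W_j$ by at most $2$. The other updates change neither quantity. Thus $\Phi-W_j$ rises by at most $2T_j$ in total during the epoch, and the lemma follows.
\end{proof}

Lemma~\ref{lem:potential} bounds the cuts made by a level in terms of the level below it. That level in turn receives cuts from above. The contraction factor $g$ is large enough to absorb this feedback.

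\begin{lemma}\label{lem:shrink}
At all times, $|P_i|\le11T_i$ for $0\le i\le L$. In each epoch of level $j$, the calls at level $j$ select at most $3T_j/\lambda$ representatives.
\end{lemma}
\begin{proof}
Fix a finite execution. Let $\sigma$ be the maximum of $|P_i|/T_i$ over all its moments and all $0\le i\le L$. By Observation~\ref{obs:weights}(3),
\[
W_j\le(2c+1)\sigma T_{j-1}=2(2c+1)\sigma T_j.
\]
By Lemma~\ref{lem:potential} and the choice of $g$, an epoch of level $j$ therefore selects at most
\begin{equation}\label{eq:selected}
\frac4g\bigl((2c+1)\sigma+1\bigr)T_j\le\frac{\sigma+1}{4\lambda}\,T_j
\end{equation}
representatives.

Level $i\ge1$ starts an epoch with one part and gains at most $4T_i$ parts from Steps 1 and 2. All its other cuts come from the at most $\lambda$ levels $j$ that cover it. Each of these has at most $T_i/T_j$ epochs in the meantime, and makes at most two cuts per selected representative. Hence
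\[
|P_i|\le1+4T_i+2\lambda\cdot\frac{\sigma+1}{4\lambda}\,T_i\le\Bigl(5+\frac{\sigma+1}2\Bigr)T_i.
\]
This also holds for $i=0$, since $|P_0|\le n\le T_0$. Taking the maximum gives $\sigma\le5+(\sigma+1)/2$, so $\sigma\le11$. Substituting in~\eqref{eq:selected} proves the second assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hierarchy}]
Property (1) follows from Step 4 and Lemma~\ref{lem:shrink}. We bound the work of each step.

Step 1 starts with balanced levels and makes at most four cuts per level. Weights therefore stay $O(D)$. Steps 1 and 2 take $O(LD)$ time, including reading the orientation bits along the relevant ancestor paths, and touch $O(L)$ parts.

To reset levels $\ell,\dots,L$, we traverse the discarded parts and collect the parts of $P_{\ell-1}$ in order, with their orientations. By Lemma~\ref{lem:shrink} and sparsity, this takes $O(T_\ell)$ time and creates at most $L$ parts. Level $\ell$ is reset at most $M/T_\ell$ times after initialization, so the total for Step 3 is $O(ML)$.

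Level $j$ has at most $M/T_j+1$ epochs. Summing over all calls to \Repair,
\[
\sum_{\text{calls}}p\,(j-j^-)\le\sum_{j=1}^L\Bigl(\frac M{T_j}+1\Bigr)\frac{3T_j}{\lambda}(j-j^-)
\le3ML+3\sum_{j=1}^LjT_j=O(ML+n).
\]
Here we used $\sum_j(j-j^-)\le\lambda L$, which holds because each level is covered at most $\lambda$ times. By Lemma~\ref{lem:repair}, the calls touch $O(ML+n)$ parts and take $(ML+n)\poly(D)$ time.

To find the next overweight part, keep a list of such parts for each level. A call at level $j$ changes no weight at levels $j^-$ and below, so the upward scan for a nonempty list resumes at $j^-+1$. The scans fit within the same bound.
\end{proof}

\section{Applications}
A \emph{query} gives a constant number of positions temporary labels, and asks for a position satisfying a fixed formula. By Theorem~\ref{thm:main}, it costs $O(1)$ updates. We will check sparsity only between complete operations. Each operation uses $O(1)$ updates, so Observation~\ref{obs:update} covers the intermediate strings with a larger constant.

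\subsection{Permutations}
\begin{proof}[Proof of Theorem~\ref{thm:perm}]
List the points in $x$-order and then again in $y$-order. Label the two halves differently, and match the two occurrences of each point. Both orders on the points are FO-definable in this string. With a balanced search tree for each coordinate, inserting or deleting a point takes $O(\log n)$ time and three string updates.

Suppose that the points avoid $\pi$, and partition the string into $t$ intervals. This divides each half into at most $t$ intervals. Form the binary matrix recording which pairs of these intervals share a point. It avoids $\pi$, since choosing a point for each one of an occurrence would give an occurrence among the points. By Theorem~\ref{thm:mt} the string is $\lceil c_\pi\rceil$-sparse, and (1) follows from Theorem~\ref{thm:main}.

For (2), we postpone harmful insertions, as Eppstein et al.~\cite{EGIS96} do for planarity. Store a $\pi$-avoiding subset of the points in the string, and keep the others in a waiting list. A new point joins the list. A deleted point is removed from wherever it is kept.

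After each operation, move points from the list to the string one at a time, until the list is empty or the stored set contains $\pi$. Containment is an FO property. In the second case, extract an occurrence with $|\pi|$ queries, each asking for a point that extends the already labelled points towards an occurrence. Then return the last inserted point to the list and stop.

The whole set contains $\pi$ exactly when the second case occurs. The stored set is always within one point of avoiding $\pi$. Each operation has at most one unsuccessful insertion, and each point is inserted successfully at most once. So there are $O(1)$ amortized string updates per operation.
\end{proof}

\subsection{Planar graphs}
A \emph{map} is a loopless multigraph with a cyclic order of the half-edges, or \emph{darts}, around each vertex, describing a planar embedding of each component. We allow extra darts, called \emph{pins}, that belong to no edge. Every vertex has at least one pin, which serves as a handle. A \emph{corner} is a place between consecutive darts around a vertex.

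Fix a spanning forest $F$. Let $\rho(x)$ be the dart after $x$ around its vertex. Let $\beta(x)$ be the opposite dart if $x$ belongs to an edge of $F$, and let $\beta(x)=x$ otherwise. The permutation $x\mapsto\rho(\beta(x))$ has one cycle for each component. This \emph{tour} walks around the component's tree and lists every dart once. The corner before a dart corresponds to the gap before it in the tour.

To encode the map, write each tour from any starting point, enclose it in a matched pair of brackets, and concatenate the results. Match the two darts of each edge. Labels distinguish brackets, pins, darts of $F$, and other darts.

\begin{claim}\label{clm:encoding}
The encoding is $4$-sparse. Lying in the same component, and lying at the same vertex, are FO-definable relations on darts.
\end{claim}
\begin{proof}
The arcs of $F$ and the bracket arcs are pairwise noncrossing. So are the remaining arcs. Indeed, contracting a tree leaves a planar embedding with one vertex, whose cyclic order is the tour with the tree darts removed, and its loops cannot cross. Contracting $t$ intervals in a noncrossing matching gives an outerplanar graph, which has at most $2t$ edges. This proves sparsity.

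Two darts are in the same component if no bracket lies between them. A walk in a tree is closed exactly when it traverses each edge an even number of times. So darts $x<y$ of one component lie at the same vertex exactly when no arc of $F$ has precisely one end in $[x,y)$.
\end{proof}

\begin{lemma}\label{lem:maps}
Each of the following operations takes $O(1)$ string updates, provided that it produces a map: adding or removing a pin; inserting an edge between two corners; deleting an edge; contracting an edge; splitting a vertex at two corners into two vertices joined by an edge, with a new pin at each; and mirroring a component.
\end{lemma}
\begin{proof}
We keep pointers to pins and to the arcs of edges. Queries find which end of an arc lies at a given vertex, the brackets of a component, and the relative order of given positions. One move changes the starting point of a tour. Pins are just unmatched positions.

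We first describe an \emph{exchange}. Suppose that an edge of $F$ with darts $f,f'$ crosses, in the string, an edge outside $F$ with darts $e,e'$. The tour has the form
\[
f\,A_1\,e\,A_2\,f'\,B_1\,e'\,B_2.
\]
Replacing the first edge by the second in $F$ swaps the successors of $f,f'$, and also those of $e,e'$. The new tour is $f\,B_1\,e'\,A_2\,f'\,A_1\,e\,B_2$, which takes two moves and four relabellings. An edge of $F$ crosses an edge outside $F$ unless it is a bridge. An edge outside $F$ always crosses an edge of $F$, by the last criterion in the proof of Claim~\ref{clm:encoding}. In either case a query finds a crossing edge.

\emph{Insertion.} Within a component, insert two darts and match them. Between two components, start the second tour $A$ at its corner and remove its brackets. Then place $fAf'$ at the corner of the first component, with the new edge in $F$.

\emph{Deletion.} If the edge is not a bridge, take it out of $F$ by an exchange if necessary, and remove its darts. If it is a bridge, the tour $fAf'B$ becomes two tours $A$ and $B$.

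\emph{Contraction and splitting.} To contract an edge, put it in $F$ by an exchange if necessary, and remove its darts. To split a vertex, insert the two darts of a new edge of $F$ at the given corners, and a pin just before each.

\emph{Mirroring.} This replaces $\rho$ by $\rho^{-1}$, and $\rho^{-1}\beta=\beta(\rho\beta)^{-1}\beta$. The new tour is thus the reversed tour, with the two darts of each edge of $F$ exchanged. That exchange does not alter the matched string, so one reversal suffices.
\end{proof}

When no embedding is supplied, we follow the changes made by a dynamic planarity algorithm. Consider a subgraph that meets the rest of the graph in one or two vertices, and whose darts are consecutive around each of them. A \emph{flip} mirrors such a subgraph. If there is only one attachment vertex, it may also, or instead, move the subgraph to another corner of that vertex.

\begin{theorem}[Holm and Rotenberg~\cite{HR20}]\label{thm:hr}
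An embedding of an initially edgeless planar graph on $n$ vertices can be maintained deterministically, under edge deletions and planarity-preserving edge insertions, in $O(\log^3n)$ amortized time per update. Apart from deleting an edge or inserting it between two corners, the algorithm changes the embedding by $O(\log n)$ amortized flips per update. Each flip is specified by a constant number of corners.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Give every vertex one permanent pin. The encoding has $O(n)$ positions. Two pins represent adjacent vertices exactly when some edge has a dart at each of their vertices. By Claim~\ref{clm:encoding}, the sentence $\varphi$ therefore translates into a fixed FO sentence about the string. If the embedding is supplied, Lemma~\ref{lem:maps} and Theorem~\ref{thm:main} give the second bound.

Otherwise, run the algorithm of Theorem~\ref{thm:hr} and simulate each flip as follows. Split each attachment vertex so that one copy holds the darts of the subgraph, and delete the new edges. The temporary pins mark the corners where those edges were. The subgraph is now one or two components, which we mirror if required. Reconnect the copies by edges at the prescribed corners, contract these edges, and remove the temporary pins.

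Every component in this process comes from the old or the new embedding by vertex splits and edge deletions, so it is planar. By Lemma~\ref{lem:maps}, a flip takes $O(1)$ string updates. The amortized time is $O(\log^3n)+\log^2n\,(\log\log n)^{O(1)}=O(\log^3n)$.
\end{proof}

\subsection{Lower bound}
\begin{proposition}\label{prop:lower}
For some fixed $c$, alphabet and formulas, any data structure for the problem of Theorem~\ref{thm:main} needs $\Omega(\log n)$ amortized probes to $\Theta(\log n)$-bit cells per update.
\end{proposition}
\begin{proof}
P\u{a}tra\c{s}cu and Demaine~\cite{PD06} proved that dynamic connectivity needs $\Omega(\log n)$ amortized probes per operation, even in a disjoint union of paths. Any choice of cyclic orders makes such a graph a map. By Lemma~\ref{lem:maps} and Claim~\ref{clm:encoding}, each edge update and each connectivity query reduces to $O(1)$ updates of an $O(1)$-sparse string with $O(n)$ positions.
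\end{proof}

\section*{AI Acknowledgment}
The proofs and the text of this paper were produced by a large language model. They have not been refereed.

\end{document}
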